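\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{ex}{Example}
\numberwithin{equation}{section}

\newcommand{\Om}{\Omega}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Ca}{\mathcal{C}}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}

\title[Gabriel's conjecture]{Gabriel's conjecture and lengths of convex curves in smooth and singular metrics of non-positive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
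We prove Gabriel's conjecture: if $f$ is holomorphic in a bounded convex domain and continuous up to the boundary, then for every $p>0$ the integral of $|f|^p$ along a convex curve in the domain is at most twice the integral along the boundary. The constant $2$ is optimal in every such domain. The inequality holds for lengths in any conformal metric of non-positive curvature, smooth or singular. For curves which meet almost every line at most $N$ times it holds with the sharp constant $N$.

The proof uses the logarithmic subharmonicity of a length function along a holomorphic family of affine maps. It also shows that the Cauchy projection of a convex curve has norm at most $\sqrt2$ in $L^2$.
\end{abstract}

\maketitle

\section{Introduction}

Comparing the integrals of a holomorphic function along two curves, one inside the other, is an old theme of function theory. It starts with the inequality of Fej\'er--Riesz~\cite{fr} for a circle and its diameter, and was developed by Gabriel~\cite{gab28,gab35}, Carlson~\cite{car} and Beurling~\cite{beu}, among others; see Granados~\cite{gra} for the history. Its central question is known as Gabriel's problem. Let $\Om\subset\C$ be a bounded convex domain and let $\Gamma\subset\overline\Om$ be a closed convex curve. One asks for the least absolute constant $A$ such that
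\begin{equation}\label{G}\tag{G}
 \int_\Gamma |f|^p\,ds\le A\int_{\partial\Om}|f|^p\,ds,\qquad p>0,
\end{equation}
for all $f$ holomorphic in $\Om$ and continuous in $\overline\Om$.

When $\Om$ is a disc, Gabriel~\cite{gab28} showed in 1928 that the best constant is $2$. For general convex domains he proved~\eqref{G} with a larger constant and conjectured that $A=2$ remains correct; see~\cite{gab35,gra}. The best upper bounds known to us are $3.7$ and $3.6$, due to Beurling and to Granados respectively (see~\cite{gra} for both).

The purpose of this note is to prove Gabriel's conjecture.

The two sides of~\eqref{G} are lengths in the conformal metric $|f|^p|dz|$, which has non-positive curvature. Our starting point is the work of Adamowicz--Veronelli~\cite{av} on such metrics. Extending planar results of Alessandrini~\cite{al} and Longinetti~\cite{lon}, they proved that the length $L(t)$ of the level curves of a harmonic function with constant boundary values on an annulus is logarithmically convex. In conformal coordinates the reason is that $L$ is an integral of exponentials of functions which are subharmonic in the deformation parameter. Consequently, the length of each curve in the family is controlled by the lengths at the ends of the family.

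We apply this principle to a different family. The level curves lying between $\Gamma$ and $\partial\Om$ do not help, because $\Gamma$ is then one of the ends. Instead, we move both curves at once by the affine maps
\[
 T_\la z=z+\la\bar z,\qquad |\la|<1.
\]
These maps preserve convexity and depend holomorphically on $\la$. At the ends of the family, that is for $|\la|=1$, the plane collapses onto a line, and the estimate we need reduces to Plancherel's theorem.

The paper is organized as follows. In {\bf Section 2} we carry out this deformation for the metric defined by a Cauchy transform. We obtain that if almost every line meets a curve $\Gamma\subset\Om$ at most $N$ times, then
\[
 \int_\Gamma\Big|\frac1{2\pi i}\int_{\partial\Om}\frac{\psi(\zeta)}{\zeta-z}\,ds(\zeta)\Big|^2ds(z)\le N\int_{\partial\Om}|\psi|^2\,ds
\]
for every $\psi\in L^2(\partial\Om)$. In fact, only a geometric mean over directions of the number of crossings matters; see Theorem~\ref{thm-cauchy}. Several ingredients are classical. The use of an analytic family of operators is that of Stein's interpolation theorem~\cite{st}, and the analytic dependence of the Cauchy integral on the curve goes back to Calder\'on~\cite{cal}. The reduction to Hilbert transforms on lines is in the spirit of the method of rotations~\cite{cz}; see also Chang--Tolsa~\cite{ct} for a different link between the Cauchy transform and projections.

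In {\bf Section 3} we deduce the length inequality
\[
 \int_\Gamma e^\vp\,ds\le N\int_{\partial\Om}e^\vp\,ds
\]
for subharmonic $\vp$ (Theorem~\ref{thm-length}). Gabriel's conjecture is the case $N=2$, $\vp=p\ln|f|$ (Theorem~\ref{thm-gabriel}). Example~\ref{ex-sharp} shows that these constants are optimal in every bounded convex domain.

{\bf Section 4} contains two consequences. The first is a lower bound for $(\ln L)'$ in convex rings, which complements the convexity result of~\cite{av}. The second gives the sharp bounds for the Cauchy projection and the Kerzman--Stein operator in the class of all convex curves.

\section{Logarithmic convexity under affine deformations}

Throughout the paper $\Om\subset\C$ is a bounded convex domain, and $\sigma$ is the positively oriented unit tangent of $\partial\Om$, defined almost everywhere. Curves are rectifiable and parametrized by arc length, so that integrals with respect to $ds$ count multiplicities. A \emph{closed convex curve} is the boundary of a bounded convex domain. The Cauchy transform of a density $\chi$ on a curve $\Gamma$ is
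\[
 \Ca_\Gamma\chi(w)=\frac1{2\pi i}\int_\Gamma\frac{\chi(z)}{z-w}\,ds(z).
\]

Let $\Gamma$ be parametrized by $s\mapsto z(s)$. We call a measurable function $N:[0,\pi)\to[1,\infty)$ a \emph{crossing bound} for $\Gamma$ if, for a.e.\ $\theta$ and for a.e.\ $c\in\R$, the equation
\[
 \re\big(e^{-i\theta}z(s)\big)=c
\]
has at most $N(\theta)$ solutions $s$. We write
\[
 \overline N=\exp\Big(\frac1\pi\int_0^\pi\ln N(\theta)\,d\theta\Big)
\]
and always assume that this number is finite. The constant $2$ is a crossing bound for every closed convex curve.

We first recall the standard facts on the Cauchy transform of the real line.

\begin{lem}\label{lem-line}
Let $a\in C_c^\infty(\R)$. Then $\Ca_\R a$ is bounded on $\C\setminus\supp a$. Its restrictions to the upper and to the lower half-plane extend continuously to $\R$. The boundary values $\Ca_+a$ and $\Ca_-a$ coincide with $\Ca_\R a$ on $\R\setminus\supp a$, and
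\begin{equation}\label{eq-planch}
 \Ca_+a-\Ca_-a=a,\qquad \|\Ca_+a\|^2_{L^2(\R)}+\|\Ca_-a\|^2_{L^2(\R)}=\|a\|^2_{L^2(\R)}.
\end{equation}
\end{lem}

\begin{proof}
With $\hat a(k)=\int_\R a(x)e^{-ikx}dx$, we have
\[
 \Ca_\R a(w)=\frac1{2\pi}\int_0^\infty\hat a(k)e^{ikw}\,dk\quad(\im w>0),\qquad
 \Ca_\R a(w)=-\frac1{2\pi}\int_{-\infty}^0\hat a(k)e^{ikw}\,dk\quad(\im w<0).
\]
The assertions follow from the integrability of $\hat a$, Fourier inversion and Plancherel's theorem.
\end{proof}

We now introduce the deformation. For $\la$ in the unit disc $\D$, the map $T_\la z=z+\la\bar z$ is real-linear and satisfies $|T_\la z|\ge(1-|\la|)|z|$. For a unit vector $\tau$ put
\[
 m_\la(\tau)=\sqrt{1+\la\bar\tau^2},
\]
using the principal branch. This function is holomorphic in $\D$ and continuous in $\overline\D$. Since $T_\la\tau=\tau(1+\la\bar\tau^2)$, we have
\begin{equation}\label{eq-m}
 |m_\la(\tau)|^2=|T_\la\tau|.
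\end{equation}

In the next two lemmas $\Gamma\subset\Om$ is a polygonal line with sides
\[
 \Gamma_j=\{z_j+s\tau_j:\ 0\le s\le l_j\},\qquad |\tau_j|=1,\quad j=1,\dots,n.
\]
We fix a density $\chi$ on $\Gamma$ which is given on $\Gamma_j$ by a function $\chi_j\in C_c^\infty((0,l_j))$, and write $\|\chi\|^2=\sum_j\int|\chi_j|^2ds$. For $\la\in\D$ and $\zeta\in\partial\Om$ define
\begin{align}
 G_\la(\zeta)&=\frac1{2\pi i}\sum_{j=1}^n\int_0^{l_j}\frac{m_\la(\tau_j)\,\chi_j(s)}{T_\la(z_j+s\tau_j-\zeta)}\,ds,\label{eq-G}\\
 L(\la)&=\int_{\partial\Om}|G_\la(\zeta)|^2\,|T_\la\sigma(\zeta)|\,ds(\zeta).\label{eq-L}
\end{align}
By~\eqref{eq-m}, $G_\la(\zeta)$ is the value at $T_\la\zeta$ of the Cauchy transform of a density on $T_\la\Gamma$ with the same $L^2$-norm as $\chi$. The squared modulus of this transform is the line element of a conformal metric, and $L(\la)$ is the length of the curve $T_\la(\partial\Om)$ in that metric. In particular,
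\[
 L(0)=\int_{\partial\Om}|\Ca_\Gamma\chi|^2\,ds.
\]

The following lemma is our counterpart of the inequality $(\ln L)''\ge0$ of~\cite{av}. As there, the decisive step is the Cauchy--Schwarz inequality.

\begin{lem}\label{lem-sub}
Either $L\equiv0$ or $\ln L$ is subharmonic in $\D$. Moreover, there is a constant $M$ such that for all $\la=re^{2i\theta}\in\D$ and $\zeta\in\partial\Om$
\begin{equation}\label{eq-bounds}
 |G_\la(\zeta)|\le M\sum_{j=1}^n|1+e^{2i\theta}\bar\tau_j^2|^{-1/2},\qquad
 L(\la)\le M\sum_{j=1}^n|1+e^{2i\theta}\bar\tau_j^2|^{-1}.
\end{equation}
\end{lem}

\begin{proof}
Since $\Gamma$ is at a positive distance from $\partial\Om$, the function $g(\la,\zeta)=m_\la(\sigma(\zeta))G_\la(\zeta)$ is holomorphic in $\la$, and it is bounded when $\la$ stays in a compact subset of $\D$. By~\eqref{eq-m} we have $L=\int_{\partial\Om}|g|^2ds$. Thus $L$ is smooth, and
\[
 \partial_\la L=\int_{\partial\Om}\bar g\,\partial_\la g\,ds,\qquad
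 \partial_\la\partial_{\bar\la}L=\int_{\partial\Om}|\partial_\la g|^2\,ds.
\]
The Cauchy--Schwarz inequality gives $|\partial_\la L|^2\le L\,\partial_\la\partial_{\bar\la}L$. Hence $\ln(L+\delta)$ is subharmonic for every $\delta>0$, and the first assertion follows as $\delta$ decreases to $0$.

To prove the bounds, use the real-linearity of $T_\la$ to rewrite~\eqref{eq-G} as
\begin{equation}\label{eq-G2}
 G_\la(\zeta)=\sum_{j=1}^n\frac{m_\la(\tau_j)}{T_\la\tau_j}\;\Ca_\R\chi_j\big(w_j(\la,\zeta)\big),\qquad
 w_j(\la,\zeta)=\frac{T_\la(\zeta-z_j)}{T_\la\tau_j}.
\end{equation}
Here $w_j\notin[0,l_j]$, because $T_\la$ is injective and $\zeta\notin\Gamma_j$. The functions $\Ca_\R\chi_j$ are bounded by Lemma~\ref{lem-line}, and $|m_\la(\tau_j)/T_\la\tau_j|=|1+\la\bar\tau_j^2|^{-1/2}$. Finally, for $|\omega|=1$ and $0\le r<1$,
\[
 |1+\omega|\le|1+r\omega|+(1-r)\le2|1+r\omega|.
\]
This proves the first bound in~\eqref{eq-bounds}. The second follows from it, after enlarging $M$, since $|T_\la\sigma|\le2$.
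\end{proof}

Next we estimate $L$ at the ends of the family. This is where the convexity of $\Om$ and the crossing bound enter.

\begin{lem}\label{lem-limit}
Let $N$ be a crossing bound for the polygonal line $\Gamma$. Then for a.e.\ $\theta\in[0,\pi)$ the following limit exists and satisfies
\[
 \lim_{r\to1^-}L(re^{2i\theta})\le N(\theta)\,\|\chi\|^2.
\]
\end{lem}

\begin{proof}
Fix $\theta$ for which the crossing bound holds and $\re(e^{-i\theta}\tau_j)\ne0$ for all $j$. For $\la=re^{2i\theta}$ we have
\[
 T_\la z=e^{i\theta}\,T_r(e^{-i\theta}z),\qquad m_\la(\tau)=m_r(e^{-i\theta}\tau).
\]
After rotating $\Om$ and $\Gamma$ we may therefore assume that $\theta=0$. Reversing the parametrization of a side does not change~\eqref{eq-G}, so we may also assume that $c_j:=\re\tau_j>0$ for all $j$. Put $x_j=\re z_j$ and
\[
 a_j(x)=\frac{m_1(\tau_j)}{2c_j}\,\chi_j\Big(\frac{x-x_j}{c_j}\Big),\qquad a=\sum_{j=1}^na_j.
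\]
Since $|m_1(\tau_j)|^2=2c_j$, we have $\|a_j\|_{L^2(\R)}^2=\frac12\int|\chi_j|^2ds$. If $a_j(x)\ne0$, then the vertical line through $x$ crosses the side $\Gamma_j$. For a.e.\ $x$ this happens for at most $N(0)$ indices $j$. Hence
\begin{equation}\label{eq-a}
 \|a\|^2_{L^2(\R)}\le\Big\|\sum_j|a_j|\Big\|_{L^2(\R)}^2\le N(0)\sum_j\|a_j\|^2_{L^2(\R)}=\frac{N(0)}2\,\|\chi\|^2.
\end{equation}

Let the interval $(\alpha,\beta)$ be the projection of $\Om$ onto the real axis. By convexity, $\partial\Om$ consists of an upper graph $\gamma_+$ and a lower graph $\gamma_-$ over $(\alpha,\beta)$, together with two vertical segments, which may reduce to points.

\emph{Claim:} If $\zeta\in\gamma_\pm$ and $\xi=\re\zeta$, then $G_r(\zeta)\to\Ca_\pm a(\xi)$ as $r\to1^-$.

\emph{Proof of the claim:} We use~\eqref{eq-G2}. As $T_rz\to2\re z$, we have
\[
 \frac{m_r(\tau_j)}{T_r\tau_j}\to\frac{m_1(\tau_j)}{2c_j},\qquad w_j(r,\zeta)\to\frac{\xi-x_j}{c_j}.
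\]
Moreover,
\[
 \im w_j(r,\zeta)=\frac{1-r^2}{|T_r\tau_j|^2}\,\im\big((\zeta-z_j)\bar\tau_j\big),
\]
which is positive when $\zeta$ lies above the line containing $\Gamma_j$, and negative when $\zeta$ lies below it. A change of variables also gives
\[
 \Ca_\pm a_j(\xi)=\frac{m_1(\tau_j)}{2c_j}\,\Ca_\pm\chi_j\Big(\frac{\xi-x_j}{c_j}\Big).
\]
Suppose that $\zeta\in\gamma_+$. If $\xi\in\supp a_j$, then $\Gamma_j$ contains a point with real part $\xi$. That point belongs to $\Om$, so it lies strictly below $\zeta$. Thus $w_j$ stays in the upper half-plane, and the $j$-th term of~\eqref{eq-G2} tends to $\Ca_+a_j(\xi)$. If $\xi\notin\supp a_j$, then $\Ca_\R\chi_j$ is continuous near the limit of $w_j$, and the $j$-th term tends to $\Ca_\R a_j(\xi)=\Ca_+a_j(\xi)$. Summing over $j$ proves the claim on $\gamma_+$. The argument on $\gamma_-$ is symmetric.

By~\eqref{eq-bounds}, the functions $G_r$ are uniformly bounded on $\partial\Om$. The factor $|T_r\sigma|$ tends boundedly to $2|\re\sigma|$. This limit vanishes on the vertical segments, while $|\re\sigma|\,ds=d\xi$ on $\gamma_\pm$. Dominated convergence, \eqref{eq-planch} and~\eqref{eq-a} now yield
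\[
 \lim_{r\to1^-}L(r)=2\int_\alpha^\beta\big(|\Ca_+a|^2+|\Ca_-a|^2\big)\,d\xi\le2\|a\|_{L^2(\R)}^2\le N(0)\,\|\chi\|^2.\qedhere
\]
\end{proof}

The two lemmas combine to give the main estimate of this section.

\begin{theorem}\label{thm-cauchy}
Let $\Om\subset\C$ be a bounded convex domain and let $\Gamma\subset\Om$ be a rectifiable curve with crossing bound $N$. Then for every $\psi\in L^2(\partial\Om)$
\begin{equation}\label{eq-cauchy}
 \int_\Gamma|\Ca_{\partial\Om}\psi|^2\,ds\le\overline N\int_{\partial\Om}|\psi|^2\,ds.
\end{equation}
\end{theorem}

\begin{proof}
Assume first that $\Gamma$ is a polygonal line, and let $\chi$ and $L$ be as above. We show that
\begin{equation}\label{eq-dual}
 \int_{\partial\Om}|\Ca_\Gamma\chi|^2\,ds=L(0)\le\overline N\,\|\chi\|^2.
\end{equation}
We may suppose that $L(0)>0$. By Lemma~\ref{lem-sub}, for $0<r<1$,
\[
 \ln L(0)\le\frac1\pi\int_0^\pi\ln L(re^{2i\theta})\,d\theta.
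\]
By~\eqref{eq-bounds}, the integrand is bounded above by a function of $\theta$ which does not depend on $r$. This function is integrable, as it has only finitely many singularities, all logarithmic. Fatou's lemma and Lemma~\ref{lem-limit} therefore give
\[
 \ln L(0)\le\frac1\pi\int_0^\pi\limsup_{r\to1^-}\ln L(re^{2i\theta})\,d\theta\le\ln\big(\overline N\|\chi\|^2\big),
\]
which is~\eqref{eq-dual}. By Fubini's theorem and~\eqref{eq-dual},
\[
 \Big|\int_\Gamma\chi\,\Ca_{\partial\Om}\psi\,ds\Big|=\Big|\int_{\partial\Om}\psi\,\Ca_\Gamma\chi\,ds\Big|\le\overline N^{1/2}\,\|\chi\|\,\|\psi\|_{L^2(\partial\Om)}.
\]
The admissible densities $\chi$ are dense in $L^2(\Gamma)$, so~\eqref{eq-cauchy} holds for polygonal lines.

For a general curve, consider the inscribed polygonal line with vertices $z(s_0),\dots,z(s_n)$, where $s_0<\dots<s_n$ is a partition of the parameter interval. Sides of zero length are discarded. Suppose that a straight line avoids the vertices and meets the $j$-th side. By the intermediate value theorem, it meets $\Gamma$ at a parameter in $(s_{j-1},s_j)$. Hence $N$ is a crossing bound for the inscribed polygonal line as well. All these polygonal lines lie in the convex hull of $\Gamma$. This is a compact subset of $\Om$, on which $\Ca_{\partial\Om}\psi$ is uniformly continuous. Letting the mesh of the partition tend to zero, we obtain~\eqref{eq-cauchy} for $\Gamma$.
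\end{proof}

\begin{rem}\label{rem-nonconvex}
The same proof gives an estimate without convexity. Replace $\partial\Om$ by any rectifiable curve $\Gamma'$ which is disjoint from the polygonal line $\Gamma$ and has a crossing bound $N'$. Lemma~\ref{lem-sub} is unchanged. In Lemma~\ref{lem-limit}, the limit of $G_r(\zeta)$ becomes $\sum_j\Ca_\pm a_j(\xi)$, with signs which depend on $j$ and $\zeta$. Its modulus is at most $|Ha|+\frac12\sum_j|a_j|$, where $H=\frac12(\Ca_++\Ca_-)$ has norm $\frac12$ in $L^2(\R)$. The area formula and~\eqref{eq-a} then give
\[
 \int_{\Gamma'}|\Ca_\Gamma\chi|^2\,ds\le\overline N\;\overline{N'}\,\|\chi\|^2.
\]
In Gabriel's problem this would only give the constant $4$. We gain a factor $2$ because each graph $\gamma_\pm$ sees all of $\Gamma$ from one side, so that the orthogonality relation in~\eqref{eq-planch} applies.
\end{rem}

\section{Metrics of non-positive curvature and Gabriel's conjecture}

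A smooth metric $e^\vp|dz|$ has Gaussian curvature $-e^{-2\vp}\Delta\vp$, so its curvature is non-positive exactly when $\vp$ is subharmonic. By Reshetnyak's theory~\cite{re}, the metrics given by arbitrary subharmonic functions $\vp$ are the local models of surfaces of bounded integral curvature with non-positive curvature measure; see also~\cite[Section 3]{av}. The next theorem compares lengths in all such metrics. We regard the constant $-\infty$ as subharmonic.

\begin{theorem}[Length inequality]\label{thm-length}
Let $\Om\subset\C$ be a bounded convex domain and let $\Gamma\subset\overline\Om$ be a rectifiable curve with crossing bound $N$. Let $\vp:\overline\Om\to[-\infty,\infty)$ be upper semicontinuous, and subharmonic in $\Om$. Then
\begin{equation}\label{eq-length}
 \int_\Gamma e^\vp\,ds\le\overline N\int_{\partial\Om}e^\vp\,ds.
\end{equation}
\end{theorem}

\begin{proof}
After a translation we have $0\in\Om$, and so $t\overline\Om\subset\Om$ for $0<t<1$.

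Suppose first that $\vp$ is real-valued and continuous in $\overline\Om$, and harmonic in $\Om$. For $0<t<1$ the function $z\mapsto\vp(tz)$ is harmonic in the convex domain $t^{-1}\Om\supset\overline\Om$. Hence $e^{\vp(tz)}=|F(z)|^2$ for some $F$ holomorphic in that domain. Cauchy's formula reads $F=\Ca_{\partial\Om}(F\sigma)$ in $\Om$. The curve $t\Gamma$ lies in $\Om$ and has the crossing bound $N$. Applying Theorem~\ref{thm-cauchy} to it, with $\psi=F\sigma$, we get
\[
 t\int_\Gamma e^{\vp(t^2z)}\,ds=\int_{t\Gamma}|F|^2\,ds\le\overline N\int_{\partial\Om}|F|^2\,ds=\overline N\int_{\partial\Om}e^{\vp(tz)}\,ds.
\]
Since $\vp$ is uniformly continuous, \eqref{eq-length} follows as $t\to1$.

In the general case, choose continuous functions $g_k:\partial\Om\to\R$ which decrease pointwise to $\vp|_{\partial\Om}$. Convex domains are regular for the Dirichlet problem, so $g_k$ has a harmonic extension $h_k\in C(\overline\Om)$. The function $\vp-h_k$ is upper semicontinuous in $\overline\Om$, subharmonic in $\Om$ and non-positive on $\partial\Om$. By the maximum principle, $\vp\le h_k$ in $\overline\Om$. The first case now gives
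\[
 \int_\Gamma e^\vp\,ds\le\int_\Gamma e^{h_k}\,ds\le\overline N\int_{\partial\Om}e^{g_k}\,ds,
\]
and we conclude by dominated convergence.
\end{proof}

\begin{theorem}[Gabriel's conjecture]\label{thm-gabriel}
Let $\Om\subset\C$ be a bounded convex domain and let $\Gamma\subset\overline\Om$ be a closed convex curve. If $f$ is holomorphic in $\Om$ and continuous in $\overline\Om$, then for every $p>0$
\[
 \int_\Gamma|f|^p\,ds\le2\int_{\partial\Om}|f|^p\,ds.
\]
For no choice of $\Om$ and $p$ can the constant $2$ be replaced by a smaller one.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm-length} with $\vp=p\ln|f|$ and $N\equiv2$. Optimality is shown in Example~\ref{ex-sharp}.
\end{proof}

The construction below is the usual one, in which $f$ concentrates at a boundary point.

\begin{ex}\label{ex-sharp}
Fix $\Om$ and $p$, and choose a point at which $\partial\Om$ has a tangent. After a rigid motion this point is the origin and $\Om$ lies in the upper half-plane. Near the origin, $\partial\Om$ is then the graph of a convex function $g\ge0$ whose slope tends to $0$ as $x\to0$. For $\ep>0$ let
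\[
 f_\ep(z)=\ep^{1/p}(z+i\ep)^{-2/p},
\]
which is holomorphic in $\{\im z>-\ep\}$. On the graph of $g$ we have $|f_\ep|^p\le\ep/(x^2+\ep^2)$, and away from the origin $|f_\ep|^p=O(\ep)$. Therefore
\[
 \limsup_{\ep\to0}\int_{\partial\Om}|f_\ep|^p\,ds\le\pi.
\]
Let $\Gamma_0$ be a curve in the open upper half-plane. Since $g(x)=o(|x|)$, the curve $\ep\Gamma_0$ lies in $\Om$ for small $\ep$, and
\[
 \int_{\ep\Gamma_0}|f_\ep|^p\,ds=\int_{\Gamma_0}\frac{ds}{|z+i|^2}.
\]
If $\Gamma_0$ is the boundary of the rectangle $[-R,R]\times[1/R,2/R]$, the last integral tends to $2\pi$ as $R\to\infty$. Thus the constant in Theorem~\ref{thm-gabriel} is optimal.

For an integer $N\ge1$, take instead a zigzag line with $N$ sides, each joining the two vertical edges of the same rectangle. It has the constant crossing bound $N$, and the integral tends to $N\pi$. Hence Theorems~\ref{thm-cauchy} and~\ref{thm-length} are sharp for every constant integer crossing bound.
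\end{ex}

\section{Level curves and the Cauchy projection}

We return first to the level curves studied in~\cite{av}. Let $\Om_1\Subset\Om_2$ be bounded convex domains, let $t_1<t_2$, and let $u$ be the continuous solution of
\[
 \Delta u=0\ \text{ in }\Om_2\setminus\overline{\Om_1},\qquad u|_{\partial\Om_1}=t_1,\qquad u|_{\partial\Om_2}=t_2.
\]
The function $u$ has no critical points in the ring, and its level curves are nested closed convex curves; see Lewis~\cite{lew}. Logarithmic convexity alone does not prevent their length from decreasing at an arbitrary rate. If the curvature is non-positive in the hole as well, we obtain a universal bound.

\begin{cor}\label{cor-level}
Let $\vp$ be subharmonic in a neighbourhood of $\overline{\Om_2}$, and let $\ell(t)=\int_{\{u=t\}}e^\vp\,ds$. Then
\[
 \ell(s)\le2\,\ell(t)\qquad\text{for }t_1\le s\le t\le t_2.
\]
If $\vp$ is smooth, then also
\[
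 (\ln\ell)'(t)\ge-\frac{\ln2}{t-t_1}\qquad\text{for }t_1<t<t_2.
\]
\end{cor}

\begin{proof}
The first assertion is Theorem~\ref{thm-length} for the domain bounded by $\{u=t\}$ and the curve $\{u=s\}$. For smooth $\vp$, the function $\ln\ell$ is smooth and convex on $(t_1,t_2)$ by~\cite[Section 2]{av}, applied between any two interior level curves. Hence, for $t_1<s<t$,
\[
 (\ln\ell)'(t)\ge\frac{\ln\ell(t)-\ln\ell(s)}{t-s}\ge-\frac{\ln2}{t-s},
\]
and it remains to let $s\to t_1$.
\end{proof}

Our last result concerns the limiting case in which the two curves coincide. The boundary of $\Om$ is a Lipschitz curve. Thus, for $\psi\in L^2(\partial\Om)$, the Cauchy integral $\Ca_{\partial\Om}(\psi\sigma)$ has non-tangential limits $P\psi$ from inside $\Om$ almost everywhere, and $P$ is a bounded projection in $L^2(\partial\Om)$; see~\cite{cal,cmm}. The operator $P-P^*$ is the Kerzman--Stein operator~\cite{ks}, which measures how far $P$ is from an orthogonal projection. For the norms of these operators on particular curves, see Feldman--Krupnik--Spitkovsky~\cite{fks} and Bolt~\cite{bolt}.

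\begin{cor}\label{cor-ks}
For every bounded convex domain $\Om$, the operator norms in $L^2(\partial\Om)$ satisfy
\[
 \|P\|\le\sqrt2,\qquad\|P-P^*\|\le1.
\]
Both constants are optimal in the class of convex domains.
\end{cor}

\begin{proof}
Assume that $0\in\Om$. Theorem~\ref{thm-cauchy} for the curve $t\,\partial\Om$, $0<t<1$, gives
\[
 t\int_{\partial\Om}\big|\Ca_{\partial\Om}(\psi\sigma)(t\zeta)\big|^2\,ds(\zeta)\le2\int_{\partial\Om}|\psi|^2\,ds.
\]
As $t\to1$, the point $t\zeta$ approaches $\zeta$ non-tangentially, since $\Om$ is convex and contains a disc centred at $0$. Fatou's lemma yields $\|P\|^2\le2$.

With respect to the range of $P$ and its orthogonal complement, we can write
\[
 P=\begin{pmatrix}I&X\\0&0\end{pmatrix}.
\]
Then $\|P\|^2=\|PP^*\|=1+\|X\|^2$ and $\|P-P^*\|=\|X\|$. This proves the second inequality, and shows that it suffices to check the optimality of the first.

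Take $\Om=(-1,1)\times(0,\ep)$ and $a\in C_c^\infty((-1,1))$. Let $\psi$ be equal to $a$ on the bottom side and to $0$ elsewhere. Then $\Ca_{\partial\Om}(\psi\sigma)=\Ca_\R a$ in $\Om$, so Lemma~\ref{lem-line} gives
\[
 \lim_{\ep\to0}\|P\psi\|_{L^2(\partial\Om)}^2=2\int_{-1}^1|\Ca_+a|^2\,dx.
\]
Choose $a(x)=e^{ikx}b(x)$ with a fixed $b\ne0$. By the Fourier representation in the proof of Lemma~\ref{lem-line}, $\|\Ca_+a-a\|_{L^2(\R)}\to0$ as $k\to+\infty$. Thus the right-hand side above tends to $2\|b\|^2_{L^2(\R)}$, while $\|\psi\|_{L^2(\partial\Om)}=\|b\|_{L^2(\R)}$.
\end{proof}

\end{document}
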